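\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Empty}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\mf}{\mathbf}
\newcommand{\G}{\mathbf G}
\newcommand{\W}{\mathbf W}
\newcommand{\sC}{\mathscr C}
\newcommand{\sB}{\mathscr B}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sM}{\mathscr M}
\newcommand{\sT}{\mathscr T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\overline{\mathbb Z}[1/p]}
\newcommand{\trho}{\tilde\rho}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Uch}{Uch}
\DeclareMathOperator{\pos}{pos}
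\DeclareMathOperator{\rank}{rank}

\title[Unipotent characters at outer automorphisms]{On the values of unipotent characters of finite groups of Lie type at outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hetz showed that the two cuspidal character sheaves of $E_7$ in characteristic $2$, normalised at an explicit regular unipotent element, have almost characters as their characteristic functions. We extend this from the group to its outer automorphisms, for all simple types and all finite fields. On the coset of any graph, field or graph-field automorphism of a Chevalley group, the Fourier transforms of the extended unipotent characters equal canonically normalised characteristic functions, with every scalar equal to $1$. For the cuspidal unipotent character sheaves on a non-identity component we give the normalisation at explicit elements. The formulas also cover the outer automorphisms of the twisted groups. For the exceptional automorphisms in types $B_2$, $G_2$, $F_4$ we reduce the problem to the prime field.
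\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a simple adjoint algebraic group over $\overline{\mathbb F}_p$, with a split Frobenius map $F$ relative to $\mathbb F_q$. Lusztig conjectured, and Shoji \cite{Sh} proved, that the unipotent almost characters of $\G^F$ are scalar multiples of the characteristic functions of the unipotent character sheaves. To obtain character values one has to know the scalars. Hetz \cite[\S5]{H1} found them for the two cuspidal character sheaves in type $E_7$, $p=2$. They are $1$ if the functions are normalised to take the value $q^{7/2}$ at a certain regular unipotent element, whose class meets the Bruhat cell of a Coxeter element. The split classical groups had been treated by Shoji \cite{Shcl}. Later, Geck \cite{Ge} completed the cuspidal unipotent case in types $F_4$, $E_6$, $E_7$, and Hetz \cite{H2} determined the scalars which are needed at unipotent elements in types $E_8$ and ${}^2\!E_6$.

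These results concern the group $\G^F$ itself. For almost simple groups one needs the values of the extended characters on a coset $\G^Fa$, where $a$ is an outer automorphism. For a graph automorphism, Digne--Michel \cite{DM94} and Malle \cite{Ma} studied Deligne--Lusztig characters on the coset, and Lusztig \cite{CDG} developed the theory of character sheaves on $\G a$. Waldspurger \cite{Wa} compared these sheaves with characters for orthogonal and twisted general linear groups, in odd characteristic and under conditions on $q$; see also Shu \cite{Shu}. For a field automorphism the problem is that of Shintani descent. Shoji \cite{Sh} solves it up to roots of unity when the degree is sufficiently divisible. The relation between descents of arbitrary degree, Fourier matrices and Frobenius eigenvalues goes back to Digne and Michel \cite{DM85}, \cite{Di}.

In this paper we treat all these cosets together, with no condition on $p$ or $q$. Let $a$ be a graph automorphism times a field automorphism. We attach to $a$ a set of sheaves $A^a_x$ on $\G a$, which are the unipotent character sheaves if $a$ is a graph automorphism. A positivity condition normalises their characteristic functions. Our main result, Theorem~\ref{main}, is the exact identity
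\[\chi_{A_x^a}=\sum_y\Delta(y)\{y,x\}\,\trho_y\qquad\text{on }\G^Fa.\]
Here the $\trho_y$ extend the $a$-stable unipotent characters, and the coefficients are Lusztig's Fourier coefficients for the \emph{connected split} group. This includes $E_6(q).2$ and the triality extension of $D_4(q)$, also in bad characteristic. Theorem~\ref{cusp} makes the normalisation explicit for every cuspidal unipotent character sheaf on a non-identity component: the function is constant and positive where the supporting class meets a suitable elliptic Bruhat cell. The result of \cite{H1} is the case $a=1$, type $E_7$, $p=2$ of these two theorems. In Section~\ref{values} we deduce a procedure for all outer automorphisms, also of twisted groups, and extend the table of values in \cite{H1} to field automorphisms.

The proof uses the convolution of functions on different cosets. Its structure constants, suitably rescaled, turn out to be integers independent of $q$, and this carries Shoji's theorem from $\G$ to $\G a$. The link between convolution and Fourier matrices is due to Lusztig \cite{Lconv}; compare Deshpande \cite{De} for unipotent groups. As in \cite{H1}, signs are fixed by means of the Hecke algebra.

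We consider unipotent characters only, and we do not address the evaluation of non-cuspidal characteristic functions by generalised Green functions. For the exceptional automorphisms in types $B_2$, $G_2$, $F_4$ we prove that a single transition matrix serves for all fields (Proposition~\ref{exc}), but we do not list its entries.

\begin{Empty}\textbf{Notation.}
We fix a pinning of $\G$ over $\mathbb F_p$, with Borel subgroup $\mf B=\mf U\mf T$, Weyl group $(\W,S)$, length function $l$ and split Frobenius map $F_p$. Let $\sigma$ be a pinned automorphism of order $d\in\{1,2,3\}$. We also allow the \emph{exceptional case}, where $\sigma$ is the isogeny with $\sigma^2=F_p$ in type $B_2$, $F_4$ ($p=2$) or $G_2$ ($p=3$), and $d=2$. Let $\Pi$ be the monoid and $\hat\Pi$ the group generated by $\sigma$ and $F_p$. We call $a\in\Pi$ \emph{positive} if $\G^a$ is finite; otherwise $a$ is an automorphism of the algebraic group. The coset $\G a\subseteq\G\rtimes\hat\Pi$ is regarded as a variety over $\mathbb F_p$ isomorphic to $\G$. Its elements act on the flag variety $\sB$.

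Throughout, $F=F_p^f$ with $f\geqslant1$, $q=p^f$ and $v=\sqrt q>0$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and $\overline\Z$ is the ring of algebraic integers. For positive $b$, let $\Uch(\G^b)$ be the set of unipotent characters of $\G^b$. Let $\CF(\G^ba)$ be the space of $\G^b$-invariant functions on $\G^ba$, with $\langle\beta,\beta'\rangle=|\G^b|^{-1}\sum_g\beta(g)\overline{\beta'(g)}$.
\end{Empty}

\section{Character sheaves on a coset}

\begin{Empty}
Let $a\in\Pi$. For a sequence $\mf w=(w_1,\dots,w_k)$ in $\W$ put
\[Y_{\mf w}=\{(g,B_0,\dots,B_k)\in\G a\times\sB^{k+1}\mid \pos(B_{i-1},B_i)=w_i,\ B_k=gB_0\}.\]
Let $K_{\mf w}$ be the direct image with compact support of $\overline{\mathbb Q}_\ell$ under $Y_{\mf w}\to\G a$. For a sequence $\mf s$ in $S$, define $\bar Y_{\mf s}$ and $\bar K_{\mf s}$ by allowing also $B_{i-1}=B_i$. The variety $\bar Y_{\mf s}$ is smooth and irreducible of dimension $\dim\G+k$, and it is projective over $\G a$. So $\bar K_{\mf s}$ is pure of weight $0$, and the decomposition theorem \cite{BBD} applies to it.

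Let $\sC_a$ be the finite set of complexes $A$ over $\overline{\mathbb F}_p$, up to isomorphism, such that $A[\dim\G]$ is a simple constituent of some ${}^p\!H^i(\bar K_{\mf s})$. If $a$ is an automorphism, these are the unipotent character sheaves on $\G a$, up to shift.
\end{Empty}

\begin{Empty}\label{facts}
Let $b$ be positive. By Lang's theorem, a commuting pair $(g,h)\in\G a\times\G b$ is $\G$-conjugate to a pair $(g',b)$, where $g'\in\G^ba$ is unique up to $\G^b$-conjugacy. For $\beta\in\CF(\G^ba)$ we write $\beta(g;h):=\beta(g')$. If $a$ is positive too, exchanging the two members of a pair gives an isometry $\CF(\G^ab)\to\CF(\G^ba)$, the Shintani descent.

For positive $a$, the group $\G$ is transitive on $\G a$, and the fibre of $\bar Y_{\mf s}$ over $a$ is a compactified Deligne--Lusztig variety. Hence the $A\in\sC_a$ are local systems, and we have a bijection $\sC_a\to\Uch(\G^a)$, $A\mapsto\rho_A$. Our convention is that $\G^a$ and Frobenius maps act on cohomology by pull-back, and that $\rho_A$ is the trace of this action on the stalk at $a$. A characteristic function of $A$ is then the Shintani descent of an extension of $\rho_A$.

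We use the following properties, which hold for every $a\in\Pi$.
\begin{enumerate}
\item[(A)] If the $F$-stable members of $\sC_a$ are given $\mathbb F_q$-structures of weight $0$, their characteristic functions are orthonormal.
\item[(B)] On a dense open subset of its support, each $A\in\sC_a$ is a shifted local system with finite monodromy.
\end{enumerate}
For positive $a$ both follow from the above. For an automorphism, (B) follows from the admissibility of character sheaves \cite[VI, 30.6]{CDG}, and (A) is Lusztig's orthogonality relation \cite[\S25]{LCS}, \cite[V, \S24; VII, \S35]{CDG}. The latter requires the cuspidal sheaves from which the $A$ are induced to be clean. For unipotent character sheaves this holds by \cite[X, \S46]{CDG} and \cite{Lcl}.
\end{Empty}

\begin{Empty}\label{Hecke}
The Hecke algebra, with basis $(T_w)$, acts on $\mathbb C[\sB^F]=\bigoplus_{\phi\in\Irr(\W)}\rho_\phi\otimes V_\phi$. The characteristic function of $K_w$ is $\psi_w(g)=\Tr(T_wg,\mathbb C[\sB^F])$. Replacing $T_w$ by $T_{\mf s}:=\prod_i(1+T_{s_i})$ gives the characteristic function $\Psi_{\mf s}$ of $\bar K_{\mf s}$.

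The map $F_p$ commutes with the $T_w$, so it acts on the factors $\rho_\phi$. If $\phi$ is $\sigma$-stable, then $\sigma$ acts on both $\rho_\phi$ and $V_\phi$. (When $\sigma$ is an automorphism, we fix its action on $V_\phi$ by choosing a real extension $\tilde\phi$ of $\phi$ to $\W\rtimes\langle\sigma\rangle$.) We obtain extensions $\trho_\phi$ with
\begin{equation}\label{trace}
\psi_w=\sum_{\phi\ a\text{-stable}}\Tr(T_wa,V_\phi)\,\trho_\phi\quad\text{on }\G^Fa,
\end{equation}
where $F_p$ acts trivially on $V_\phi$. The number $\langle\psi_w,\psi_{w'}\rangle$ is the trace of $T_u\mapsto T_wT_{a(u)}T_{w'^{-1}}$ on the Hecke algebra, so it is a polynomial in $q$.
\end{Empty}

The proof of the next result adapts an argument of Lusztig, see \cite[\S14]{LCS}.

\begin{Prop}\label{pos}
Each $A\in\sC_a$ can be defined over $\mathbb F_p$, with weight $0$, in such a way that all simple subquotients over $\mathbb F_p$ of all ${}^p\!H^{i+\dim\G}(\bar K_{\mf s})$ have the form $A[\dim\G](-i/2)$. The sign $\eps_A:=(-1)^i$ is the same for all occurrences of $A$.
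\end{Prop}
\begin{proof}
Let $K$ be any finite direct sum of complexes $\bar K_{\mf s}$ in which all $A$ occur, and let $\Psi$ be its characteristic function. Suppose that $A$ has an $F_p$-orbit of length $m$, and define $A$ over $\mathbb F_{p^m}$ with weight $0$. The eigenvalues $\alpha$ of $F_p^m$ on the multiplicity space of $A[-i]$ in $K$ have absolute value $p^{mi/2}$. By (A), the orbit contributes $m|\sum_{i,\alpha}(-1)^i\alpha^{f/m}|^2$ to $\langle\Psi,\Psi\rangle$ if $m\mid f$, and $0$ otherwise. In both cases the contribution is
\[\sum_{(i,\alpha),(i',\alpha')}\ \sum_{\gamma^m=\alpha\overline{\alpha'}}(-1)^{i+i'}\gamma^f.\]
The sign is determined by $|\gamma|=p^{(i+i')/2}$, so no terms cancel in the sum over all orbits. Since $\langle\Psi,\Psi\rangle$ is a polynomial in $p^f$, every $\gamma$ is an integral power of $p$. Hence $m=1$, all $i+i'$ are even, and $\alpha/|\alpha|$ depends only on $A$. We absorb this last factor into the $\mathbb F_p$-structure of $A$.
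\end{proof}

\begin{Empty}\label{norm}
Let $\chi_A\in\CF(\G^Fa)$ be $\eps_A$ times the characteristic function for this structure. Then
\[\Psi_{\mf s}=\sum_Ac_{A,\mf s}(v)\chi_A,\qquad\psi_w=\sum_Ac_{A,w}(v)\chi_A,\]
with integral Laurent polynomials independent of $F$. They involve only powers $v^i$ with $(-1)^i=\eps_A$. The $c_{A,\mf s}$ have non-negative coefficients, and for given $A$ they are not all zero. Thus \emph{$\chi_A$ is the unique characteristic function of $A$ of norm $1$ with $\langle\chi_A,\Psi_{\mf s}\rangle\geqslant0$ for all $\mf s$.}

For positive $a$, the $\mathbb F_p$-structure defines a unitary extension $\trho_A$ of $\rho_A$ to $\G^a\rtimes\langle F_p\rangle$, which we call \emph{canonical}. We have
\begin{equation}\label{shintani}
\chi_A(g;h)=\eps_A\,\trho_A(h;g)\quad\text{for commuting }(g,h)\in\G a\times\G F.
\end{equation}
The empty sequence $\mf s$ shows that the action of $F_p$ in \ref{Hecke} is the canonical one.

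Now let $a$ be an automorphism of order $n$. The actions of $g^n\in C_\G(g)$ on the stalks $A_g$ form an automorphism of $A$, which is a scalar. So there is a constant $\theta(A)$ with $\chi_A(g;g^nh)=\theta(A)\chi_A(g;h)$; compare \cite[I, 3.3]{Sh}.
\end{Empty}

\section{Parametrisation of unipotent characters}

\begin{Empty}\label{split}
We recall some results of \cite[Ch.~4, 11]{L84}. To each family $\sF\subseteq\Irr(\W)$ belongs a finite group $\Gamma$, the set $\sM_\sF$ of conjugacy classes of pairs $(g,\tau)$ with $g\in\Gamma$ and $\tau\in\Irr(C_\Gamma(g))$, and an embedding $\sF\to\sM_\sF$, $\phi\mapsto x_\phi$. The special character has the label $o:=(1,1)$. The Fourier matrix
\[\{(g,\tau),(g',\tau')\}=\frac1{|C_\Gamma(g)||C_\Gamma(g')|}\sum_{\substack{t\in\Gamma\\ tg't^{-1}\in C_\Gamma(g)}}\tau'(t^{-1}g^{-1}t)\,\tau(tg't^{-1})\]
is hermitian and unitary. It is extended by zero to $X=\coprod_\sF\sM_\sF$. We have $\Uch(\G^F)=\{\rho_y\mid y\in X\}$ with $\rho_{x_\phi}=\rho_\phi$, and the almost characters are
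\[R_x=\sum_y\Delta(y)\{y,x\}\rho_y.\]
Here $\Delta(y)=1$, except that $\Delta(y)=-1$ for the two labels outside the principal series in each of the three exceptional families (those with $\phi(1)=512$ in $E_7$ or $4096$ in $E_8$). In terms of Deligne--Lusztig characters, $R_{x_\phi}=|\W|^{-1}\sum_w\phi(w)R_w$.

Put $\kappa_y=\Delta(y)/\{y,o\}$, where $o$ always refers to the family under consideration. By \cite[4.26]{L84}, $|\G^F|/\rho_y(1)$ is a polynomial in $q$ of the form
\begin{equation}\label{degree}
|\G^F|/\rho_y(1)=\pm\kappa_yq^{n_\sF}+\text{higher powers of }q,
\end{equation}
where the sign and $n_\sF$ depend only on the family of $y$.

In the canonical extension of $\rho_y$, the map $F$ acts by a root of unity $\lambda_y$, the Frobenius eigenvalue. As in \cite[\S3]{H1}, we choose the labels so that $\lambda_y=\tau(g)/\tau(1)$ for $y=(g,\tau)$, multiplied by a fixed primitive fourth root of unity $\zeta$ if $\Delta(y)=-1$. The label $y$ is determined by $\lambda_y$ and the real numbers $\{y,x_\phi\}$, apart from the two principal series labels of an exceptional family. In types $A$, $D$, $E_6$ the $\{y,x_\phi\}$ alone suffice, apart from the two cuspidal labels of $E_6$. See \cite[\S6]{DM90}. Finally,
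\begin{equation}\label{gauss}
\sum_y\{y,x\}\lambda_y^{\pm1}\{y,o\}=\lambda_x^{\pm1}\{x,o\}.
\end{equation}
To see this, sum first over $\tau$, using the orthogonality relations of $C_\Gamma(g)$. In an exceptional family it is a direct check with four terms.
\end{Empty}

\begin{Empty}\label{twisted}
Let $\sigma$ be an automorphism, possibly trivial, and $a=\sigma F_p^e$ with $e>0$. Put $R_{\tilde\phi}=|\W|^{-1}\sum_w\tilde\phi(w\sigma)R_w\in\CF(\G^a)$. By \cite[Theorem~3.8]{L84} and the decomposition theorem,
\[\eps_Ac_{A,\mf s}(v)=\sum_\phi\langle\rho_A,R_{\tilde\phi}\rangle\Tr(T_{\mf s}\sigma,V_\phi).\]
The $T_{\mf s}$ span the Hecke algebra, and the traces are linearly independent. So \eqref{trace} gives
\begin{equation}\label{mult}
\langle\chi_A,\trho_\phi\rangle=\eps_A\langle\rho_A,R_{\tilde\phi}\rangle\in\mathbb R\qquad(A\in\sC_a).
\end{equation}
We need the following consequences of \cite[4.23, 6.6, 6.20]{L84}.
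\begin{enumerate}
\item[(i)] If $\sigma=1$ and $\rho_A=\rho_y$, then $\eps_A=\Delta(y)$. So \eqref{mult} equals $\{y,x_\phi\}$.
\item[(ii)] If $\sF$ is $\sigma$-stable, then so is each $\phi\in\sF$, and the corresponding family of $\Uch(\G^a)$ has $|\sM_\sF|$ members. For the special $\phi\in\sF$ we can, and do, choose $\tilde\phi$ so that \eqref{mult} is positive on this family.
\item[(iii)] If $\sigma\neq1$, then $\Gamma$ is an elementary abelian $2$-group, or $\Gamma=S_3$ in type $E_6$. In the latter case some $A$ satisfies $|\langle\rho_A,R_{\tilde\phi}\rangle|=\{x_\phi,o\}$ for all $\phi\in\sF$.
\end{enumerate}
\end{Empty}

Shoji's theorem \cite[II, Theorems~3.2, 4.1]{Sh}, valid for all $p$ by \cite{Lcl}, states that $\sC_1=\{A_x\mid x\in X\}$, where $R_x$ is a multiple of $\chi_{A_x}$. It gives our starting point.

\begin{Lm}\label{start}
We have $\chi_{A_x}=R_x$ for all $x\in X$.
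\end{Lm}
\begin{proof}
By \eqref{trace}, $\langle R_x,\Psi_{\mf s}\rangle=\sum_\phi\{x_\phi,x\}\Tr(T_{\mf s},V_\phi)$. By \ref{twisted}(i), this is $c_{A,\mf s}(v)\geqslant0$, where $A\in\sC_F$ has $\rho_A=\rho_x$. Now apply the characterisation in \ref{norm}.
\end{proof}

\section{Convolution}

For $\beta\in\CF(\G^Fa)$ and $\beta'\in\CF(\G^Fa')$ put $(\beta*\beta')(g'')=\sum_{gg'=g''}\beta(g)\beta'(g')$. On complexes this corresponds to the direct image with compact support under the multiplication $\G a\times\G a'\to\G aa'$.

\begin{Lm}\label{conv}
For $A\in\sC_a$ and $A'\in\sC_{a'}$ we have $\chi_A*\chi_{A'}=\sum_{A''\in\sC_{aa'}}N_{AA'}^{A''}(v)\chi_{A''}$, with integral Laurent polynomials $N_{AA'}^{A''}$ independent of $F$.
\end{Lm}
\begin{proof}
Let $\sT_a$ be the class of complexes on $\G a$ over $\mathbb F_p$ whose perverse cohomology has only composition factors $A[\dim\G](j/2)$, with $A\in\sC_a$ and $j\in\Z$. It is closed under twists, shifts and cones, and we must show that $A*A'\in\sT_{aa'}$.

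By Proposition~\ref{pos}, $\bar K_{\mf s}\in\sT_a$. The variety $\bar Y_{\mf s}$ is stratified by the $Y_{\mf s'}$ for the subsequences $\mf s'$ of $\mf s$. By induction $K_{\mf s}\in\sT_a$, and taking reduced words we get $K_{\mf w}\in\sT_a$ for all $\mf w$.

Next consider the points $((g,B_0,\dots,B_k),(g',B'_0,\dots,B'_n))$ of $Y_{\mf w}\times Y_{\mf w'}$ with a given position $u=\pos(B_0',B_0)$. Send such a point to
\[(gg',B_0',B_0,\dots,B_k,gB_0',\dots,gB'_n)\in Y_{\mf w''},\qquad\mf w''=(u,\mf w,a(u)^{-1},a(\mf w')).\]
A fibre consists of the $g\in\G a$ which take $(B_0',B_0)$ to a prescribed point of the $\G$-orbit $O\subseteq\sB^2$ of type $a(u)$. So, up to a universal homeomorphism, our map is a pull-back of $\G\times O\to O\times O$, $(t,z)\mapsto(z,tz)$. The stabilisers on $O$ are connected, solvable and split. Hence the direct images with compact support of $\overline{\mathbb Q}_\ell$ under this map are geometrically constant, with powers of $p$ as Frobenius eigenvalues. It follows that $K_{\mf w}*K_{\mf w'}\in\sT_{aa'}$, and then $\bar K_{\mf s}*\bar K_{\mf s'}\in\sT_{aa'}$.

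Finally, $\bar K_{\mf s}$ is an iterated extension over $\mathbb F_p$ of complexes $A[-i](-i/2)$, and these extensions split over $\overline{\mathbb F}_p$. The associated long exact sequences therefore have zero connecting maps, also after convolution. So the perverse cohomology sheaves of $A*A'$ are, up to twist, subquotients of those of some $\bar K_{\mf s}*\bar K_{\mf s'}$.
\end{proof}

\begin{Lm}\label{denom}
For each $a$ there is an integer $c\geqslant1$ with the following property for all large $f$. If $\beta=\sum_{A\in\sC_a}m_A\chi_A$ has values in $\Zp$, then all $cm_A$ lie in $\Zp$.
\end{Lm}
\begin{proof}
The stalks of $A$ are twisted subquotients of those of some $\bar K_{\mf s}$, so $\chi_A$ has values in $\Zp$. We argue by descending induction on the support. Let $A_1,\dots,A_k$ be the members of $\sC_a$ with a given support $Z$, of codimension $\delta$. Choose a smooth dense open $Z^\circ\subseteq Z$ over $\mathbb F_p$ which avoids all supports not containing $Z$, and on which the $A_i$ are shifts of local systems $\sE_i$. These are geometrically irreducible and pairwise non-isomorphic, of weight $\delta$. By (B), their sum has a finite geometric monodromy group $H$.

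The Frobenius elements at the points of $Z^\circ(\mathbb F_q)$ lie in one coset of $H$. For large $f$, Chebotarev's theorem provides for each $\eta$ in this coset a point $g_\eta$ whose Frobenius element is conjugate to $\eta$. Schur orthogonality on the coset gives
\[|H|q^\delta m_{A_i}=\sum_\eta\Bigl(\beta-\sum_{\operatorname{supp}A\supsetneq Z}m_A\chi_A\Bigr)(g_\eta)\,\overline{\chi_{A_i}(g_\eta)}.\]
So the product of the numbers $|H|$ over all supports can be taken for $c$.
\end{proof}

\begin{Lm}\label{laurent}
Let $R\in\overline{\mathbb Q}(v)$ and let $c\geqslant1$ be an integer. If $cR(p^k)\in\Zp$ for all large $k$, then $R$ is a Laurent polynomial.
\end{Lm}
\begin{proof}
Write $R=P/(v^jQ)$, where $P$, $Q$ are coprime polynomials over the integers of a number field and $Q(0)\neq0$. By B\'ezout's identity, $c'/Q(p^k)\in\Zp$ for a fixed integer $c'\neq0$. Let $N\in\Z[v]$ be the norm of $Q$. Then the part of $N(p^k)$ prime to $p$ is bounded. So is its $p$-part, because $N(0)\neq0$. Hence $N$ and $Q$ are constant.
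\end{proof}

\begin{Empty}\label{ext}
If $\rho_y\in\Uch(\G^F)$ is $\sigma$-stable, then so is its canonical extension, which therefore extends further to $\G^F\rtimes\hat\Pi$. We choose such an extension $\trho_y$. For the other $y$, let $\trho_y$ be the canonical extension. Write $\trho_y^{\,a}$ for the restriction to $\G^Fa$, taken to be $0$ if $\rho_y$ is not $a$-stable. The non-zero $\trho_y^{\,a}$ are orthonormal, and their values are algebraic integers since $\lambda_y$ is a root of unity. For non-zero factors we have the first of the following formulas, and we define a bilinear product $\circledast$ by the second:
\[\trho_y^{\,a}*\trho_{z}^{\,a'}=\delta_{yz}\frac{|\G^F|}{\rho_y(1)}\,\trho_y^{\,aa'},\qquad \trho_y^{\,a}\circledast\trho_{z}^{\,a'}:=\delta_{yz}\,\kappa_y\,\trho_y^{\,aa'}.\]
For $A\in\sC_a$ put $M_{Ay}=\langle\chi_A,\trho_y^{\,a}\rangle$.
\end{Empty}

\begin{Prop}\label{rigid}
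Let $a,a'\in\Pi$ and $A\in\sC_a$.
\begin{enumerate}
\item[(a)] The numbers $M_{Ay}\overline{M_{By}}$, for $B\in\sC_a$, are independent of $F$. So are the numbers $M_{Ay}M_{A'y}\overline{M_{A''y}}$, for $A'\in\sC_{a'}$ and $A''\in\sC_{aa'}$.
\item[(b)] There is an $a$-stable family $\sF$, independent of $F$, with $\chi_A=\sum_{y\in\sM_\sF}M_{Ay}\trho_y^{\,a}$. We write $A\in\sC_{a,\sF}$.
\item[(c)] For $A'\in\sC_{a'}$, the function $\chi_A\circledast\chi_{A'}$ is a linear combination of the $\chi_{A''}$ with integer coefficients independent of $F$.
\end{enumerate}
\end{Prop}
\begin{proof}
(a) Convolution with $\rho_y(1)|\G^F|^{-1}\rho_y$ is the orthogonal projection $e_y$ onto $\mathbb C\trho_y^{\,a}$. By Lemma~\ref{start}, $\rho_y$ is a combination of the $\chi_{A_x}$ with constant coefficients. So by Lemma~\ref{conv}, $e_y$ preserves the span of the $\chi_A$, and its matrix entries $P_{AB}=M_{Ay}\overline{M_{By}}$ are rational functions of $v$ over $\overline{\mathbb Q}$.

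If some $M_{Ay}$ is non-zero, then $\trho_y^{\,a}$ lies in that span, and so $\trho_y^{\,a}=\sum_A\overline{M_{Ay}}\chi_A$. In either case Lemma~\ref{denom} gives $cM_{Ay}\in\Zp$ for large $f$. By Lemma~\ref{laurent}, the $P_{AB}$ are Laurent polynomials. They satisfy $\sum_B|P_{AB}|^2=P_{AA}$ for infinitely many real $v$, hence identically. If $k$ is the highest exponent in a non-zero row $(P_{AB})_B$, the left side has degree $2k$, so $k\leqslant0$. Likewise the lowest exponent is $\geqslant0$. Thus the $P_{AB}$ are constant.

Next, $M_{Ay}M_{A'y}\overline{M_{A''y}}=\rho_y(1)|\G^F|^{-1}\langle e_y(\chi_A*\chi_{A'}),\chi_{A''}\rangle$. This is again a rational function of $v$ to which Lemma~\ref{laurent} applies. Its absolute value is constant by what we have just shown, so it is constant.

(b) We have
\[\langle R_o*\chi_A,\chi_A\rangle=\sum_{y\in\sM_\sF}\frac{|\G^F|}{\kappa_y\rho_y(1)}|M_{Ay}|^2.\]
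The left side is an integral Laurent polynomial in $v$. By (a) and \eqref{degree}, its coefficient of $q^{n_\sF}$ is $\pm\sum_{y\in\sM_\sF}|M_{Ay}|^2$. This sum is therefore $0$ or $1$. It is $1$ for some $a$-stable $\sF$ by \eqref{trace}, since $\chi_A$ is not orthogonal to all $\Psi_{\mf s}$.

(c) We may assume that $A$ and $A'$ belong to the same family. Then $\chi_A\circledast\chi_{A'}$ is a combination of the $e_y(\chi_A*\chi_{A'})$, so it lies in the span of the $\chi_{A''}$. Its coefficient at $\chi_{A''}$ is $\sum_y\kappa_yM_{Ay}M_{A'y}\overline{M_{A''y}}$. By (a) and \eqref{degree}, this is up to sign the coefficient of $q^{n_\sF}$ in $N_{AA'}^{A''}$.
\end{proof}

\section{The scalars on an arbitrary coset}

For $a\in\Pi$ let $X^a$ be the union of the $\sM_\sF$ for the $a$-stable families $\sF$.

\begin{Thm}\label{main}
Let $\sigma$ be an automorphism. There are bijections $X^a\to\sC_a$, $x\mapsto A_x^a$ $(a\in\Pi)$, independent of $F$, and for every $F$ a choice of the extensions $\trho_y$ in \ref{ext}, independent of $a$, with the following properties.
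\begin{enumerate}
\item[(a)] For all $a\in\Pi$ and $x\in X^a$,
\[\chi_{A_x^a}=R_x^a:=\sum_y\Delta(y)\{y,x\}\,\trho_y^{\,a}.\]
\item[(b)] We have $A_x^1=A_x$ and $\theta(A_x)=\lambda_x$. If $a=F_p^e$ with $e>0$, then $A_x^a$ corresponds to the character $\rho_x$ of $\G^a$.
\item[(c)] Let $d=2$ and $a=\sigma F_p^e$ with $e>0$. Let $\omega_x$ be the scalar by which $a^2$ acts in $\trho_{A_x^a}$. Then $\omega_x=\lambda_x^2\,\omega_o$ and $\theta(A_x^\sigma)=\lambda_x^2\,\theta(A_o^\sigma)$.
\end{enumerate}
\end{Thm}

The only choice in the construction is that of $A_o^\sigma$ in each family; (a) with $x=o$ then fixes the $\trho_y$. For $\sigma\neq1$, the label $x$ of a sheaf can be read off from its scalar products $\{x_\phi,x\}$ with the principal series characters, see \ref{split}. The one ambiguous pair in type $E_6$ is separated by (c). The proof occupies \ref{field}--\ref{labels}.

\begin{Empty}\label{field}
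In this paragraph $\sigma$ may be exceptional. Let $b=F_p^e$ with $e>0$, fix a family $\sF$, and let $B\in\sC_b$ correspond to the special character $\rho_o$ of $\G^b$. We compute $\langle\chi_B,\trho_y^{\,b}\rangle$ after Shintani descent. By \eqref{shintani} and by \eqref{mult}, with the roles of $b$ and $F$ exchanged, it equals $\langle\rho_y,R_o\rangle$. Since $\chi_B$ has norm $1$, we get
\begin{equation}\label{unit}
\chi_B=\sum_{y\in\sM_\sF}\kappa_y^{-1}\trho_y^{\,b}.
\end{equation}
So on this family $\circledast$-multiplication by $\chi_B$ is the isometry $J\colon\trho_y^{\,a}\mapsto\trho_y^{\,ab}$.

By Proposition~\ref{rigid}(c), $J\chi_A=\pm\chi_{A'}$ for some $A'\in\sC_{ab}$ independent of $F$. By \eqref{trace}, $J$ takes the function $\Psi_{\mf s}$ on $\G^Fa$ to the function $\Psi_{\mf s}$ on $\G^Fab$. Hence the sign is $+$, by \ref{norm}. Every $A'$ occurs, because no $\chi_{A'}$ is orthogonal to all $\Psi_{\mf s}$. Thus $J$ induces a bijection $\sC_a\to\sC_{ab}$ which preserves the numbers $M_{Ay}$.

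With Lemma~\ref{start}, this proves (a) when $a$ is a power of $F_p$. It also reduces the rest of (a) to the powers of $\sigma$.
\end{Empty}

\begin{Empty}\label{invertible}
Let $\sigma\neq1$ be an automorphism and $\sF$ a $\sigma$-stable family. Here $\Delta=1$. We choose $\trho_o$ according to \ref{twisted}(ii). For $d=3$ the real extension $\tilde\phi$ is unique, so this choice serves for $\sigma^2$ as well. By \ref{field} and \ref{twisted}(ii), $\sC_{\sigma^i,\sF}$ has $|\sM_\sF|$ members, and all of them have $M_{Ao}>0$. Hence all $\rho_y$ with $y\in\sM_\sF$ are $\sigma$-stable, and these $\chi_A$ form a basis of the span of the $\trho_y^{\,\sigma^i}$. Moreover:
\begin{enumerate}
\item[$(\dagger)$] An integral combination of these $\chi_A$ with norm $1$ and positive coefficient at $\trho_o$ is one of the $\chi_A$.
\end{enumerate}

We claim that some $A\in\sC_{\sigma,\sF}$ has $|M_{Ay}|=\{y,o\}$ for all $y\in\sM_\sF$. Multiplication by $R_x$ with respect to $\circledast$ has the eigenvalue $\{y,x\}/\{y,o\}$ on $\trho_y^{\,\sigma}$. Put $t_y=|M_{Ay}|^2-\{y,o\}^2$. Then
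\begin{equation}\label{defect}
\sum_yt_y\frac{\{y,x\}}{\{y,o\}}=\langle R_x\circledast\chi_A,\chi_A\rangle-\delta_{xo}\in\Z.
\end{equation}

If $\Gamma$ is abelian, the eigenvalues are $\pm1$, so by $(\dagger)$ multiplication by $R_x$ permutes the $\chi_A$. For $x\neq o$ its trace is $0$, so it fixes none of them. Thus \eqref{defect} vanishes for all $x$, and all $t_y$ are zero, for every $A$.

If $\Gamma=S_3$, take $A$ as in \ref{twisted}(iii). Then $t_y=0$ except possibly for the three labels outside the principal series. These are $y_0=(g_2,\mathrm{sgn})$ and $y_\pm=(g_3,\tau^{\pm1})$, where $g_i$ has order $i$ and $\tau\neq1$. The left side of \eqref{defect} is $t_{y_0}+t_{y_+}+t_{y_-}=0$ for $x=o$. For $x=(1,\tau')$ with $\tau'(1)=2$, it is $-t_{y_+}-t_{y_-}=t_{y_0}$. This integer lies in $[-\frac14,\frac34]$, so it is $0$. For $x=y_+$ we now get $2t_{y_+}-t_{y_-}=3t_{y_+}\in\Z$. Both $t_{y_+}$ and $t_{y_-}=-t_{y_+}$ are at least $-\frac19$, so both vanish. This proves the claim.
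\end{Empty}

\begin{Empty}
Take $A$ as in the claim; by Proposition~\ref{rigid}(a) the same $A$ works for all $F$. Write $\chi_A=\sum_y\eta_y\{y,o\}\trho_y^{\,\sigma}$, with $|\eta_y|=1$ and $\eta_o=1$. Its $d$-th power for $\circledast$ is $\sum_y\eta_y^d\{y,o\}\rho_y$. By $(\dagger)$ this is $R_z$ for some $z$ independent of $F$, so
\[\eta_y^d=\{y,z\}/\{y,o\}.\]
If $d=2$, the $\eta_{x_\phi}$ are real by \eqref{mult}. So $\{x_\phi,z\}=\{x_\phi,o\}$ for all $\phi$, and $z=o$ by \ref{split}. If $d=3$, then $|\Gamma|\leqslant2$ and $\eta_y^3=\pm1$. In this case we replace $\chi_A$ by $R_z\circledast\chi_A$, which replaces $\eta_y$ by $\eta_y^4$.

In both cases we now have $\eta_y^d=1$. Multiply $\trho_y$ by the character $\sigma\mapsto\eta_y$, $F_p\mapsto1$ of $\hat\Pi$. Then $\chi_A=R_o^\sigma$, and $R_x^{\sigma^i}$ is the $\circledast$-product of $R_x$ with $i$ copies of $\chi_A$. By Proposition~\ref{rigid}(c) and $(\dagger)$, it equals $\chi_{A'}$ for some $A'=:A_x^{\sigma^i}$ independent of $F$. The $R_x^{\sigma^i}$ are orthonormal, so these sheaves are distinct, and they exhaust $\sC_{\sigma^i,\sF}$. This proves (a).
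\end{Empty}

\begin{Empty}\label{labels}
For (b) and (c) we may take $F=F_p^e$. Let $A_x^F$ correspond to $\rho_{x'}$. Then $o'=o$ by \eqref{unit}, and $\{x',x_\phi\}=\{x,x_\phi\}$ by \ref{twisted}(i). For a commuting pair $(g,h)\in\G\times\G F$, evaluate (a) at $(gh,h)$. By \eqref{shintani},
\begin{equation}\label{loop}
\sum_y\Delta(y)\{y,x\}\lambda_y\,\rho_y(g;h)=\Delta(x')\,\trho_{x'}(h;gh)=\Delta(x')\lambda_{x'}\,\overline{\rho_{x'}(g;gh)}.
\end{equation}
The substitution $(g,h)\mapsto(g,gh)$ is an isometry which multiplies $R_z$ by $\theta(A_z)$. First take $x=o$, for which $\rho_o$ is real, and form the scalar product of \eqref{loop} with $R_z$. By \eqref{gauss} we get $\theta(A_z)=\lambda_z$. Then take any $x$ and form the scalar product with the real function $R_o$. We get $\lambda_x\{x,o\}=\lambda_{x'}\{x',o\}$, so $\lambda_{x'}=\lambda_x$. By \ref{split} and since $o'=o$, it follows that $x'=x$. This proves (b).

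Let $d=2$ and fix a $\sigma$-stable family. Its Fourier matrix $\Upsilon$ is real and symmetric, with $\Upsilon^2=1$. Let $\Lambda$, $\Omega$, $\Theta$ be the diagonal matrices with entries $\lambda_x$, $\omega_x$, $\theta(A_x^\sigma)$. For commuting $(g,h)\in\G\sigma\times\G F$, let $\mf r(g,h)$ be the column of the values $\trho_y(g;h)$. By (a), applied to $\sigma$ and to $a=\sigma F$,
\[\mf r(g,g^2h)=\Upsilon\Theta\Upsilon\,\mf r(g,h),\qquad\Upsilon\Lambda\,\mf r(g,h)=\bigl(\eps_{A_x^a}\trho_{A_x^a}(h;gh)\bigr)_x.\]
Apply the second formula also to the pair $(g^{-1},g^2h)$. Since $g^2h=(gh)^2h^{-1}$, we obtain $\Upsilon\Lambda\,\overline{\mf r(g,g^2h)}=\Omega\Upsilon\overline\Lambda\,\overline{\mf r(g,h)}$. The entries of $\mf r$ are linearly independent functions, so
\[\Upsilon\Lambda\Upsilon\,\overline\Theta=\Omega\,\Upsilon\overline\Lambda\Upsilon.\]
By \eqref{gauss}, the entries $(x,o)$ and $(o,x)$ give $\omega_x=\lambda_x^2\,\overline{\theta(A_o^\sigma)}$ and $\theta(A_x^\sigma)=\lambda_x^2\,\overline{\omega_o}$. As $\lambda_o=1$, this proves (c) and completes the proof of Theorem~\ref{main}.\qed
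\end{Empty}

\begin{Prop}\label{exc}
In the exceptional case, let $a=\sigma F_p^e$ with $e\geqslant0$. The $\chi_A$ $(A\in\sC_a)$ form a basis of the span of the $\trho_y^{\,a}$. For suitable extensions, the matrix $(M_{Ay})$ is the same as for $e=0$ and $F=F_p$.
\end{Prop}
\begin{proof}
The first assertion follows from Proposition~\ref{rigid}(b), since $|\Uch(\G^a)|$ is the number of $\sigma$-stable unipotent characters of $\G^F$, namely $4$, $8$ or $21$; see \cite[\S4.5]{GM}. The matrix is independent of $e$ by \ref{field}. Apply Proposition~\ref{rigid}(a) to $A,A'\in\sC_\sigma$ and to the sheaf $A''=B\in\sC_{F_p}$ of \eqref{unit}. It shows that all $M_{Ay}M_{A'y}$ are independent of $F$. So each column is independent of $F$ up to a sign, which is absorbed by the choice of $\trho_y$.
\end{proof}

\section{The normalisation of the cuspidal character sheaves}

In this section $\sigma$ is an automorphism, and $r$ is the number of its orbits on $S$. We call $w\in\W$ \emph{minimal elliptic} if $\mf T^{w\sigma}$ is finite and $w$ has minimal length in its $\sigma$-conjugacy class. The next lemma follows the method of \cite[I, \S5]{LW}; compare \cite{HL}. It holds for any semisimple adjoint group.

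\begin{Lm}\label{smooth}
Let $w$ be minimal elliptic. Then $Y_w\to\G\sigma$ is smooth of relative dimension $l(w)$, and the stabilisers of $\G$ on $Y_w$ are finite of order prime to $p$.
\end{Lm}
\begin{proof}
Let $(g,\mf B,g\mf B)\in Y_w$. The image of the differential at this point, translated to $\operatorname{Lie}\G$, contains $(1-\operatorname{Ad}g)\operatorname{Lie}\G+\operatorname{Lie}\mf B$. Let $\xi$ be a linear form vanishing on it. Call a Borel subgroup \emph{good} if it contains $C_{\mf B}(g)$ and $\xi$ vanishes on its Lie algebra. All $g^i\mf B$ are good. Any Borel subgroup on a minimal gallery between good ones $B'$, $B''$ is good, as it contains $B'\cap B''$ and its Lie algebra lies in $\operatorname{Lie}B'+\operatorname{Lie}B''$.

Join $\mf B,g\mf B,\dots,g^n\mf B$ by minimal galleries. The resulting gallery consists of good subgroups, and braid moves preserve this property. For suitable $n$, the product $w\sigma(w)\cdots\sigma^{n-1}(w)$ in the braid monoid is left divisible by the longest element of $\W$, see \cite{GKP}, \cite{HN}. So some Borel subgroup opposite to $\mf B$ is good. Hence $\xi=0$, and $C_{\mf B}(g)$ embeds in $\mf B/\mf U\cong\mf T$. Its image lies in $\mf T^{w\sigma}$, by the Bruhat decomposition.
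\end{proof}

\begin{Empty}\label{adapted}
Let $A=A_x^\sigma$ be cuspidal. It is clean (see \ref{facts}), so it is the extension by zero of $\sE[-\delta]$, where $\sE$ is a local system on a $\G$-class $\Sigma\subseteq\G\sigma$ of codimension $\delta$. The class is distinguished, that is, $C^\circ_\G(g)$ is unipotent for $g\in\Sigma$; see \cite[II, \S10; VI, 30.2]{CDG}.

Suppose that $w$ is minimal elliptic and that $\Sigma$ meets $\mf Bw\mf B\sigma$. By Lemma~\ref{smooth}, the preimage of $\Sigma$ in $Y_w$ has dimension $\dim\G-\delta+l(w)$, and all its orbits have dimension $\dim\G$. So $l(w)\geqslant\delta$, with equality if and only if there are finitely many orbits. In that case we call $w$ \emph{adapted} to $\Sigma$.
\end{Empty}

\begin{Thm}\label{cusp}
Let $A=A_x^\sigma$ be cuspidal.
\begin{enumerate}
\item[(a)] Let $w$ be adapted to $\Sigma$. Then for every $F$ the set $\Sigma\cap\mf B^Fw\mf B^F\sigma$ is non-empty, and for all $g$ in it
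\[R_x^\sigma(g)=\chi_A(g)=q^{\delta/2}\rank\sE.\]
\item[(b)] An adapted element exists if $\sigma\neq1$, and also if $\delta=r$.
\end{enumerate}
\end{Thm}

Thus $R_x^\sigma$ is the characteristic function obtained by letting $F$ act on $\sE_g$ as the scalar $q^{\delta/2}$, and its other values are given by the character of the component group of $C_\G(g)$ on $\sE_g$. In type $E_7$ with $p=2$ we have $\delta=r=7$, and the element $u_0$ of \cite[\S5]{H1} is $\G^F$-conjugate into the cell of a Coxeter element. So we recover the result proved there.

\begin{proof}
(a) Fix a representative $\dot w$ over $\mathbb F_p$ and $t\in\mf T^F$, and put $Z=\Sigma\cap\mf Ut\dot w\mf U\sigma$. As $\mf T^{w\sigma}$ is finite, every $\mf B$-orbit in $\Sigma\cap\mf Bw\mf B\sigma$ meets $Z$, and it does so in finitely many $\mf U$-orbits. So $Z$ is a non-empty finite union of $\mf U$-orbits. These are free by Lemma~\ref{smooth}, and $\sE$ is constant on each of them.

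The group $\mf T^F$ acts trivially on the $\mf U^F$-fixed vectors of a unipotent representation. Therefore the sum of $\trho_y$ over $\mf U^Ft\dot w\mf U^F\sigma$ is independent of $t$. By Theorem~\ref{main}, the same holds for $\chi_A$. The sum of $\chi_A$ over $\mf B^Fw\mf B^F\sigma$ is $|\mf B^F|\langle\chi_A,\psi_w\rangle$, so
\[|\mf U^F|^{-1}\sum_{g\in Z^F}\chi_A(g)=c_{A,w}(v).\]
The same argument applies to each $F^j$, and gives
\[\eps_A(-1)^\delta\Tr\bigl(F^j,H^0(Z,\sE)\bigr)=c_{A,w}(v^j)\qquad(j\geqslant1).\]
The eigenvalues of $F$ on $H^0(Z,\sE)$ have absolute value $v^\delta$. Hence they are all equal to $v^\delta$, and $c_{A,w}$ is a non-zero multiple of $v^\delta$. By \ref{norm}, $\eps_A=(-1)^\delta$. Since $F$ has a single eigenvalue, it fixes each $\mf U$-orbit in $Z$. So $Z^F\neq\emptyset$, and $\chi_A$ has the stated value on $Z^F$.

(b) Let $g\in\Sigma$ and let $\sB_g\neq\emptyset$ be its fixed point set in $\sB$. We use the formula $\delta=r+2\dim\sB_g$, see \cite[II.10.15]{Sp}.

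\emph{The case $\delta=r$.} Let $\mf s$ consist of one reflection from each $\sigma$-orbit on $S$. Its product $w$ is minimal elliptic. The fibre of $\bar Y_{\mf s}$ over $g$ is non-empty, so it has dimension at least $r$. It is the union of the fibres of the $Y_u$, for the subproducts $u$ of $w$. Let $u\neq w$, and let $I\subsetneq S$ be the union of the orbits involved in $u$. Each point of the fibre of $Y_u$ determines a $g$-stable parabolic subgroup of type $I$. There are finitely many of these, since each contains a member of the finite set $\sB_g$. By Lemma~\ref{smooth}, applied to their adjoint quotients, the fibre has dimension at most $l(u)<r$. So the fibre of $Y_w$ is non-empty, and $w$ is adapted.

\emph{Two cases due to Lusztig.} In types $A$ and $D$ with $d=2$, each distinguished class has a single $\G$-orbit as its preimage in $Y_w$, for some minimal elliptic $w$ \cite[Theorem~0.3]{Ldist}. This $w$ is adapted. Distinguished unipotent classes have adapted elements in all types, by \cite[III, Theorems~1.3(d), 1.14]{LW}.

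\emph{Type $D_4$ with $d=3$, and type $E_6$.} Let $\rho\in\Uch(\G^{\sigma F_p})$ have the same label as $A$. By \eqref{trace} and \eqref{mult}, $c_{A,w}(1)=\pm\langle\rho,R_w\rangle$. The Harish-Chandra restrictions of $\chi_A$ vanish \cite[VI, 31.15]{CDG}. So $c_{A,w}=0$ if $w$ lies in a proper $\sigma$-stable standard parabolic subgroup, and $\rho$ is cuspidal.

By \cite[13.9]{C}, the degree polynomial of $\rho$ is then prime to $\Phi_6$. We have $\rho(1)=|\W|^{-1}\sum_w\langle\rho,R_w\rangle R_w(1)$. The polynomial $R_w(1)$ is divisible by $\Phi_6$ unless $w\sigma$ has characteristic polynomial $\Phi_6^2$ in type $D_4$, or $\Phi_6^3$ in type $E_6$. Such $w$ form one elliptic class, of minimal length $4$ and $12$ respectively \cite{GKP}. For a minimal $w$ in this class we get $c_{A,w}\neq0$, so $\Sigma$ meets $\mf Bw\mf B\sigma$. Thus $\delta\leqslant l(w)$, and $w$ is adapted if equality holds. In type $D_4$ we have $\delta\in\{2,4\}$, and we are done.

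In type $E_6$ it remains to show that $\delta\in\{4,12\}$ if $\Sigma$ is not unipotent. Let $g=su$ be the Jordan decomposition and $\mf H=C_\G^\circ(s)$.

If $p\neq2$, then $u\in\mf H$, and $\mf H$ is semisimple because $\Sigma$ is distinguished. Its type is $F_4$, $C_4$, $B_3A_1$, $A_3A_1$ or $A_2A_2$, see \cite{DM18}. The class of $u$ in $\mf H$ carries a cuspidal local system \cite[I, \S6; IV, \S17]{CDG}. By the classification in \cite{LIC}, there is no such class in types $B_3$ and $C_4$. Such a class is regular in type $A$, and it is regular or $F_4(a_3)$ in type $F_4$. So $\delta=\dim C_{\mf H}(u)$ is $4$ or $12$.

If $p=2$, we may assume after conjugation that $1\neq s\in\mf T^\sigma$ and $u\in(\mf U\cap\mf H)\sigma$. The group $\G^\sigma$ has type $F_4$. The connected centre of $C_{\G^\sigma}(s)$ centralises $\mf H$ and $g$, so it is trivial. As $s$ has odd order, $C_{\G^\sigma}(s)$ has type $A_2A_2$. Then $\mf H$ has type $A_2^3$, and $\sigma$ centralises one factor and exchanges the other two. So $C^\circ_{\mf H}(u)$ is isogenous to the connected centraliser of a unipotent element in a group of type $A_2A_2$. It contains no non-trivial torus, so that element is regular, and $\delta=4$.
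\end{proof}

\section{Character values}\label{values}

Every automorphism of a finite simple group of Lie type is induced by an element of $\G^b\alpha$, for suitable $\G$, $\sigma$ and $b,\alpha\in\Pi$ with $b$ positive. In the next statement $b$ need not be split.

\begin{Cor}
The values on $\G^b\alpha$ of the extended unipotent characters of $\G^b$ are obtained by an explicit recursion from either the functions $\chi_A$ with $A\in\sC_a$ for an automorphism $a$, or the ordinary unipotent characters of some group $\G^{b'}$. The recursion uses only the matrices of Theorem~\ref{main} and Proposition~\ref{exc}, the signs $\eps_A$, Frobenius eigenvalues and complex conjugation.
\end{Cor}
\begin{proof}
Consider a commuting pair $(g,h)\in\G a\times\G F$, where $a$ has degree $e>0$ and $F_p$ has degree $1$. By Theorem~\ref{main} or Proposition~\ref{exc}, together with \eqref{shintani}, two lists of values determine each other: the $\trho_y(g;h)$ for $\G^F$, and the $\trho_A(h;g)$ for $\G^a$. If $b$ is a power of $F_p$, the required values form the first list for $(a,F)=(\alpha,b)$. Otherwise $F_p$ generates $\hat\Pi/\langle b\rangle$, so we may assume that $\alpha=F$, and they form the second list for $a=b$.

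Replacing $g$ by $(gh^{-1})^{\pm1}$ changes the first list only by Frobenius eigenvalues and possibly complex conjugation. Replacing $h$ by $(hg^{-d})^{\pm1}$ does the same to the second list. If $f<2e$, the first move lowers $e$ to $|e-f|$. If $f\geqslant2e$, the second lowers $f$ to $|f-de|$, since $d\leqslant3$. So we reach $e=0$, where Theorem~\ref{main} expresses the first list by character sheaves, or $f=0$, where the second list consists of ordinary character values.
\end{proof}

\begin{Empty}
For a field automorphism of order $m$ of $\G^{F^m}$, one step suffices. Let $g\in\G^{F^m}F$. The pair $(g,F^m)$ is conjugate to a pair $(F,uF^m)$ with $u\in\G^F$. By Theorem~\ref{main}, the canonical extensions of the unipotent characters of $\G^{F^m}$ satisfy
\[\trho_y(g)=\Delta(y)\sum_x\{x,y\}\Delta(x)\lambda_x^m\,\rho_x(u)\qquad\text{for every }m\geqslant1,\]
where the $\rho_x$ are characters of $\G^F$; compare \cite{DM85}, \cite{Di}.

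We end with type $E_7$ and $p=2$. Let $u_0,\dots,u_3$ represent the regular unipotent classes of $E_7(q)$, where $u_j$ is the element called $u_{a_0^j}$ in \cite{H1}. Inserting the values at the end of \cite[\S5]{H1}, we obtain the values $q^{-7/2}\trho_y(g)$ for the exceptional family of $E_7(q^m)$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$m$ & $\trho_y$ & $u\sim u_0$ & $u\sim u_1$ & $u\sim u_2$ & $u\sim u_3$\\
\hline
odd & $\phi_{512,11}$ & $0$ & $\zeta^{m+1}$ & $0$ & $-\zeta^{m+1}$\\
odd & $\phi_{512,12}$ & $0$ & $-\zeta^{m+1}$ & $0$ & $\zeta^{m+1}$\\
odd & $E_7[\pm\zeta]$ & $-1$ & $0$ & $1$ & $0$\\
\hline
even & $\phi_{512,11}$, $\phi_{512,12}$ & $0$ & $0$ & $0$ & $0$\\
even & $E_7[\pm\zeta]$ & $-1$ & $\mp\zeta^{m+1}$ & $1$ & $\pm\zeta^{m+1}$\\
\hline
\end{tabular}
\end{center}
\end{Empty}

\end{document}
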